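\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\g}{\mathsf g}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Super-roughness of stepped surfaces\\ over a random substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study surfaces whose heights differ by integers from those of a given substrate. Special substrates produce all weighted measures on boxed plane partitions. Independent uniform substrate heights produce the Cardy--Ostlund model, for which physicists have long predicted that the height variance at low temperature grows like $\log^2L$ instead of $\log L$.

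We prove this prediction in two settings: for the ground state of the nearest neighbor model, and for a family of exponentially decaying interactions whose effective temperature $T$ takes every value in $(0,T_c)$. The heights are asymptotically Gaussian with variance
$$\frac1{16\pi^2}\Bigl(1-\frac{T^2}{T_c^2}\Bigr)^2\log^2L .$$
The proof approximates the mean height by a linear statistic of a determinantal point process, formed by the zeros of a Riemann theta function.
\end{abstract}

\tableofcontents

\section{Introduction}

Borodin, Gorin and Rains \cite{BGR} found that boxed plane partitions remain exactly solvable when the lozenges carry weights built from theta functions. For the $q$-Racah degeneration of their weights, three kinds of results are now available.

(1) The correlations are determinantal with an explicit kernel. The inversion of the Kasteleyn matrix rests on the addition law for the theta function \cite{BGR}.

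(2) The surface has a limit shape, and locally it converges to translation-invariant Gibbs measures \cite{BGR,DK}.

(3) The fluctuations converge to the Gaussian free field, the logarithmically correlated field expected of a rough surface \cite{DK,GH,DDL}. For uniform weights this is also known for a large class of polygons \cite{Hu}.

These results describe a surface in a regular medium. It is a basic question what remains of them in a disordered one. Cardy and Ostlund \cite{CO} and Toner and DiVincenzo \cite{TD} predicted that (3) breaks down. Below a critical temperature $T_c$ the surface should be \emph{super-rough}: the variance of the height difference at distance $R$ should be
\begin{equation}\label{pred}
 \frac{\mathcal A}{(2\pi)^2}\log^2R .
\end{equation}
Renormalization group computations give $\mathcal A=2\tau^2-2\tau^3+O(\tau^4)$, where $\tau=1-T/T_c$, see \cite{CL,RLW}. Simulations of ground states give values of $\mathcal A$ between about $0.5$ and $0.6$, see \cite{ZMS,RB}. The same behavior is seen numerically for tilings with independent random weights \cite{PRLSW}.

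On the rigorous side, Garban and Sep\'ulveda \cite{GS} proved a logarithmic lower bound at high temperature for every substrate. Duits and Van Peski \cite{DV} found a solvable dimer model with independent weights and determined the fluctuations of its turning points. To our knowledge, \eqref{pred} has not been proved in any model.

In this paper we prove \eqref{pred} with the exact amplitude
$$\mathcal A=\tfrac12\bigl(1-T^2/T_c^2\bigr)^2=2\tau^2-2\tau^3+\tfrac12\tau^4 ,$$
see Theorem \ref{main}. This agrees with both known terms of the expansion, and it gives $\mathcal A=1/2$ at $T=0$.

Our starting point is the mechanism behind (1). The addition law is the genus one case of Fay's identity \cite{Fay}, which gives solvable lozenge weights in every genus \cite{Fock,BCT}. In those models the heights of the gaseous facets form a discrete Gaussian vector governed by the period matrix of a real curve \cite{BN}. We choose a curve whose real ovals form a two-dimensional lattice and regard this vector as a random surface in its own right. Its partition function is the theta function of the curve, and the substrate is a point of the real Jacobian. Jacobi inversion then turns the average over the substrate into a determinantal process.

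Divisors with one point on each oval are classical, see \cite[Chapter VI]{Fay} and \cite{KO}. At zero temperature we use the description of the Voronoi cell of a graph as a zonotope \cite{BHN} and its tiling by spanning trees \cite{ABKS,BBY}. The mean ground state energy of a general graph is in effect computed in \cite{dJS}. The new steps are the two formulas of Section \ref{sec:mean} for the mean height, and the asymptotic analysis.

Two limitations should be stated. At positive temperature the interaction must be the solvable one defined below, and we do not treat the nearest neighbor interaction. We also do not prove \eqref{pred} for tilings with independent lozenge weights.

\section{Model and results}

\subsection{Probability models}

Let $\LL\subset\mathbb C$ be the triangular or the square lattice with unit spacing, containing $0$ and $1$, and let $\rho$ be the area per lattice point. Let $D$ be the open hexagon with vertices $Le^{\pi ik/3}$ in the first case and the square $(-L,L)^2$ in the second. Put $V=\LL\cap D$ and $n=|V|$.

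A \emph{substrate} is a vector $t\in\R^V$. A \emph{surface over $t$} is a vector $\phi\in t+\Z^V$, extended by zero to the rest of $\LL$. The substrate matters only modulo $\Z^V$. We take its coordinates independent and uniform on $[0,1)$, and $\E$, $\Var$, $\Cov$ refer to this randomness. There are two models.

\medskip\noindent\emph{Ground state.} Let $\cE_0(\phi)=\sum(\phi_j-\phi_k)^2$, the sum being over the edges of $\LL$. For almost every $t$ a unique surface over $t$ minimizes $\cE_0$. Denote it by $Y=(Y_x)_{x\in V}$.

\medskip\noindent\emph{Capacitance model.} Fix $r\in(0,1/2)$. Let $K_j$ be the closed disc of radius $r$ centered at $j\in\LL$, and let $\Omega=D\setminus\bigcup_jK_j$. The boundary of $\Omega$ consists of the circles $C_j=\partial K_j$, $j\in V$, and an outer Jordan curve $C_\partial$. Let $\cE(\phi)$ be the Dirichlet integral of the harmonic function on $\Omega$ that equals $\phi_j$ on $C_j$ and $0$ on $C_\partial$. Then
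$$\cE(\phi)=\sum_{\{j,k\}}c_{jk}(\phi_j-\phi_k)^2+\sum_jc_j\phi_j^2 ,$$
with positive couplings that decay exponentially in $|j-k|$ and in the distance to the boundary, respectively. Given $t$, set
$${\rm Prob}\{\phi\}\propto\exp\bigl(-\tfrac\pi2\cE(\phi)\bigr),\qquad\phi\in t+\Z^V .$$
Write $\langle\cdot\rangle_t$ for the corresponding average and $Y_x=\langle\phi_x\rangle_t$ for the mean height.

The temperature is controlled by $r$. For $p\in\mathbb C=\R^2$ let $u_p$ be the continuous function of linear growth that equals $p\cdot j$ on $K_j$ for all $j\in\LL$ and is harmonic elsewhere. By rotational symmetry the mean of $|\nabla u_p|^2$ over a period cell is $\kappa|p|^2$. The constant $\kappa$ is the effective conductivity of the array of discs, and it takes all values in $(1,\infty)$ as $r$ varies. In the Gaussian field with energy $\frac\pi2\cE$ the observable $e^{2\pi i\phi}$ has scaling dimension $1/\kappa$. The Cardy--Ostlund critical point is where this dimension equals $1$, so $T/T_c=1/\kappa$.

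\subsection{Relation to boxed plane partitions}

This subsection is not used in the proofs. Let $\LL$ be triangular, and let $e_1,e_2,e_3$ be unit lattice vectors with zero sum. A plane partition in the $L\times L\times L$ box is described by a height function $h$ with fixed boundary values whose increments along each $e_i$ lie in $\{\frac13,-\frac23\}$. Fix one such function $h_0$, and let $\bar h$ be the discrete harmonic extension of its boundary values.

Three numbers in $\frac13+\Z$ with zero sum have the least sum of squares exactly when they are $\frac13,\frac13,-\frac23$. Hence the minimizers of $\cE_0$ over the substrate $h_0-\bar h$ are exactly the functions $h-\bar h$.

Now take $t=h_0-\bar h-\beta^{-1}\Delta^{-1}F$, where $\Delta$ is the matrix of $\cE_0$ and $F\in\R^V$. As $\beta\to\infty$, the measure proportional to $e^{-\beta\cE_0/2}$ converges to the measure on plane partitions with weight $\exp\sum_vF(v)h(v)$. Every measure given by positive lozenge weights has this form, cf.\ \cite[Section 2.3]{BGR}. So the $q$-distributions and the first model above come from the same energy. The former arise near a highly degenerate substrate, and the latter from a typical one.

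\subsection{Results and their interpretation}

Set $\ell=L/\log L$ and $|z|_+=1+|z|$. Put
$$\alpha=1\ \text{ for the ground state},\qquad \alpha=1-\kappa^{-2}\ \text{ for the capacitance model}.$$

\begin{theorem}\label{main}
In both models $\E Y_x=0$, and uniformly in $x,y\in V$ with $|x|,|y|\le\ell$,
\begin{equation}\label{maineq}
 \E\,Y_xY_y=\frac{\alpha^2}{16\pi^2}\bigl(\log^2L-\log^2|x-y|_+\bigr)+O\bigl(\log^{3/2}L\,\log\log L\bigr).
\end{equation}
For any fixed number of such points $x_1,\dots,x_m$, all subsequential limits in law of $(Y_{x_1},\dots,Y_{x_m})/\log L$ are centered Gaussian, with covariance given by the limit of $\E\,Y_{x_a}Y_{x_b}/\log^2L$. In the capacitance model the thermal fluctuations are smaller:
$$\E\langle(\phi_x-Y_x)^2\rangle_t=\frac{\log L}{2\pi^2\kappa}+O(1).$$
\end{theorem}

In particular, if $|x-y|\ge L^\varepsilon$, then $\phi_x-\phi_y$ has total variance asymptotic to $\alpha^2\log^2|x-y|/(8\pi^2)$. This is \eqref{pred} with $\mathcal A=\alpha^2/2$.

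Here is an informal explanation. The height at $x$ turns out to be the potential of an array of random dipoles, one at each site. Two dipoles at distance $d$ have a positive correlation of order $d^{-2}$, which just fails to be summable. So the dipoles at distance about $R$ from $x$ contribute $\log R$ to the variance, and summing over dyadic $R$ gives $\log^2L$.

Throughout, constants depend only on $\LL$, $r$ and $m$. We write $p\times q=\im(\bar pq)$ and
$$\g(z)=-\frac{z}{2\pi|z|^2},\qquad W=\{z:|z|\le2\ell\},\qquad\eta(d)=\min\{1,\ d^{-c}+(d/\ell)^c\}.$$
Here $c\in(0,1)$ is a constant that may decrease finitely many times. Note that $\sum_{d\le4L}\eta(d)/d=O(\log\log L)$.

\section{Weight sums}

In this section we consider the capacitance model. Let $\upsilon_j$ be the harmonic measure of $C_j$ in $\Omega$. Let $\Lambda$ be the matrix of $\cE$ and $G=\Lambda^{-1}$. The function $G_j=\sum_kG(j,k)\upsilon_k$ is the potential of a unit charge on $K_j$, when all other discs with centers in $V$ are neutral conductors.

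Let $\Sigma$ be the Schottky double of $\Omega$, a compact Riemann surface of genus $n$. Write $\bar y$ for the mirror image of $y\in\Sigma$. The differentials $\omega_j=2i\,\partial G_j$ satisfy $\im\omega_j=dG_j$ and extend holomorphically to $\Sigma$. They are real along $\partial\Omega$, and with the circles oriented counterclockwise,
$$\oint_{C_k}\omega_j=\delta_{jk}.$$
Fix a point $o$ on a straight piece of $C_\partial$, within bounded distance of the middle of a side of $D$. The Abel map $A(y)=\int_o^y\omega$ is defined modulo $\Z^V$ on $\overline\Omega$, where $\im A=G\upsilon$. The period matrix is $2iG$, and the theta function is
$$\theta(z)=\sum_{N\in\Z^V}\exp(-2\pi N\cdot GN+2\pi iN\cdot z).$$

\begin{lemma}\label{poisson}
For $t,b\in\R^V$ we have $\theta(t)>0$ and
\begin{equation}\label{char}
 \theta(t+2iGb)=\theta(t)\,e^{2\pi b\cdot Gb}\,\langle e^{-2\pi ib\cdot\phi}\rangle_t,\qquad Y=-\tfrac1\pi G\nabla\log\theta(t).
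\end{equation}
Moreover $\E Y=0$ and $\E\langle(\phi_x-Y_x)^2\rangle_t=G(x,x)/\pi$.
\end{lemma}

\begin{proof}
Poisson summation gives $\theta(z)=const\cdot\sum_N\exp(-\frac\pi2\cE(N+z))$ with a positive constant. This implies \eqref{char}. It also shows that the Hessian of $\log\theta$ is $-\pi\Lambda+\pi^2\Lambda\Gamma\Lambda$, where $\Gamma$ is the covariance matrix of $\phi$ given $t$. Derivatives of the periodic function $\log\theta$ have mean zero.
\end{proof}

We use Riemann's theorem in the following form \cite[Chapter II, \S3]{Mum}. There is a vector $\mathcal K$ such that, modulo the period lattice:
\begin{itemize}
\item $\theta(z)=0$ if and only if $z=A(q_1)+\dots+A(q_{n-1})+\mathcal K$ for some $q_l\in\Sigma$;
\item if $y\mapsto\theta(z-A(y))$ is not identically zero, then it has $n$ zeros, and they form the unique effective divisor $\sum p_j$ of degree $n$ with $z=\sum A(p_j)+\mathcal K$.
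\end{itemize}

\section{Correlation kernel}

\subsection{Zeros of the theta function}

For real $t$ put $T_t(y)=\theta(t-A(y))$.

\begin{proposition}\label{zeros}
The function $T_t$ has one simple zero $p_j$ on each $C_j$, $j\in V$, and no other zeros. For a uniform substrate and bounded measurable functions $F_j$,
\begin{equation}\label{det}
 \E\prod_jF_j(p_j)=\det\Bigl[\int_{C_j}F_j\,\omega_k\Bigr]_{j,k}.
\end{equation}
\end{proposition}

\begin{proof}
We have $T_t(o)>0$. For $y\in C_j$ write $A(y)=a+iGe_j$ with $a$ real, and write a surface over $t-a$ as $N+t-a$ with $N\in\Z^V$. By \eqref{char},
\begin{equation}\label{oval}
 T_t(y)=(\text{positive factor})\cdot e^{\pi i(t_j-a_j)}\,\langle(-1)^{N_j}\rangle_{t-a}.
\end{equation}
When $y$ goes once around $C_j$, the vector $a$ increases by $e_j$, so the last factor, which is real, changes sign. This gives a zero on each circle, and there are only $n$ zeros in all. It follows that
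\begin{equation}\label{imK}
 \im\mathcal K\equiv-G\mathbf 1\pmod{2G\Z^V}.
\end{equation}
So for any $p\in\prod_jC_j$ the vector $\sum A(p_j)+\mathcal K$ is real modulo periods. By Riemann's theorem
\begin{equation}\label{abel}
 p\mapsto t=\sum_j\re A(p_j)+const
\end{equation}
is a bijection of $\prod_jC_j$ onto $(\R/\Z)^V$. Its inverse is smooth because the zeros are simple. Its Jacobian $\det[\omega_k(p_j)]$ therefore never vanishes. The Jacobian integrates to $1$, so it is the density of $p$. Integrating row by row gives \eqref{det}.
\end{proof}

\subsection{Two formulas for the mean height}\label{sec:mean}

Fix $x\in V$ and a point $y_x\in C_x$. On each circle $C_j$ let $f^x_j$ be a primitive of $\omega_x$. It is continuous for $j\ne x$, and for $j=x$ we place its jump at $y_x$. Set
$$S_x=\sum_jf_j^x(p_j).$$
Lift \eqref{abel} to a homeomorphism between the universal covers. Let $\mathcal U\subset\R^V$ be the image of the region in which the lift of $p_x$ lies between two fixed consecutive lifts of $y_x$. Then $\mathcal U$ is connected, its translates by $\Z e_x$ cover almost all of $\R^V$, and by \eqref{abel}
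\begin{equation}\label{tx}
 t_x=S_x+const\quad\text{on }\mathcal U .
\end{equation}

The first formula will show that $Y_x$ is an average of translates of $S_x$. It rests on a Lee--Yang property. Define
$$Z_t(\lambda)=\sum_{N\in\Z^V}e^{-\frac\pi2\cE(N+t)}\lambda^{N_x},\qquad\lambda\in\mathbb C\setminus\{0\}.$$
Completing the square shows that, for real $s$,
\begin{equation}\label{tilt}
 Z_t(e^s\lambda)=const\cdot Z_{t(s)}(\lambda),\qquad t(s)=t-\tfrac s\pi Ge_x .
\end{equation}

\begin{lemma}\label{LY}
All zeros of $Z_t$ are real and negative.
\end{lemma}

\begin{proof}
By \eqref{tilt} and \eqref{char}, it is enough to show that $\theta(t+2ibGe_x)=0$, with $t$ and $b$ real, forces $2b$ to be an odd integer. Apply Riemann's theorem and take imaginary parts. We have $\im A(q)=G\upsilon(q)$ and $\im A(\bar q)=-G\upsilon(q)$ for $q\in\overline\Omega$. Hence \eqref{imK} gives points $q_l\in\overline\Omega$ and signs such that
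$$\sigma:=\sum_{l=1}^{n-1}\pm\upsilon(q_l)\equiv\mathbf 1+2be_x\pmod{2\Z^V}.$$
Harmonic measures sum to at most $1$, so $\sum_j|\sigma_j|\le n-1$. The $n-1$ coordinates $\sigma_j$ with $j\ne x$ are odd integers. Therefore $\sigma_x=0$, and $2b$ is odd.
\end{proof}

\begin{proposition}\label{upper}
$\E Y_x^2\le\Var S_x$.
\end{proposition}

\begin{proof}
Suppose $Z_t(-1)\ne0$, and let $k(t)$ be the winding number of $Z_t$ along the unit circle. Since $\log|Z_t(\lambda)|\le O(1+\log^2|\lambda|)$, Hadamard factorization and Lemma \ref{LY} give
$$Z_t(\lambda)=const\cdot\lambda^{k(t)}\prod_l(1+a_l\lambda)\prod_l(1+b_l/\lambda)$$
with summable $a_l,b_l\in(0,1)$. By \eqref{tilt}, $k(t(s))=k(t)+\#\{a_le^s>1\}-\#\{b_le^{-s}>1\}$. Let $\nu(ds)=ds/(4\cosh^2\frac s2)$. This is a symmetric probability measure, and $\nu\{s:ae^s>1\}=a/(1+a)$. Thus
$$\langle N_x\rangle_t=\frac{Z_t'(1)}{Z_t(1)}=\int k(t(s))\,\nu(ds),\qquad Y_x(t)=\int\bigl[k(t(s))+t(s)_x\bigr]\nu(ds).$$

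Let $a=\re A(y_x)$. By \eqref{oval}, $Z_{t-a}(-1)$ vanishes only if $p_x(t)=y_x$. So $k(t-a)$ is constant on $\mathcal U$, and by \eqref{tx} the function $k(t-a)+t_x-S_x(t)$ is constant there too. The latter function is $\Z^V$-periodic, hence constant almost everywhere. We obtain
$$Y_x(t-a)=\int S_x(t(s))\,\nu(ds)+const .$$
The law of $t$ is invariant under translations, so the claim follows from Jensen's inequality.
\end{proof}

The second formula computes covariances of $Y_x$ with linear statistics. For $y\in\Omega$ let $\xi_y$ be the meromorphic differential on $\Sigma$ with simple poles of residue $1$ at $y$ and $-1$ at $o$, and with zero integral over each $C_j$. Define a holomorphic function on $\Omega$ and a matrix by
\begin{equation}\label{defM}
 \psi_j(y)=\frac1\pi\oint_{C_j}f^x_j\,\xi_y,\qquad M^x_{jk}=\int_{C_j}f_j^x\,\omega_k .
\end{equation}
Let $\gamma$ be a path in $\Omega$ from $o$ to $y_x$ that meets the boundary orthogonally, along straight segments.

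\begin{proposition}\label{klein}
Let $H_x=Y_x-S_x$. For every $j\in V\setminus\{x\}$,
$$\Cov\bigl(H_x,f_j^x(p_j)\bigr)=\im\int_\gamma\psi_j\,\omega_j .$$
The function $\psi_j$ is single-valued and vanishes at $o$. Its imaginary part equals $0$ on $C_\partial$, equals $M^x_{jk}$ on $C_k$ for $k\ne j$, and equals $M^x_{jj}-f_j^x$ on $C_j$.
\end{proposition}

\begin{proof}
Let $E$ be the prime form of $\Sigma$. For $y\in\Omega$ consider, as a function of $w$,
$$\frac{\theta(t+A(w)-A(y))\,T_t(w)}{\theta(t)\,T_t(y)}\cdot\frac{E(y,o)}{E(w,y)E(w,o)}.$$
The multipliers cancel, so this is a meromorphic differential on $\Sigma$ with the same poles and residues as $\xi_y$ \cite[Chapter II]{Fay}. It vanishes at every $p_j$. Hence it equals $\xi_y-\sum_kc_k(y)\omega_k$, where the coefficients are determined by
\begin{equation}\label{cramer}
 \sum_kc_k(y)\,\omega_k(p_j)=\xi_y(p_j),\qquad j\in V .
\end{equation}
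Comparing the constant terms of the Laurent expansions at $w=y$ gives
$$\sum_k\partial_k\log\theta(t)\,\omega_k=-d\log T_t-\sum_kc_k\omega_k+(\text{a term independent of }t).$$
Integrate the imaginary part along $\gamma$. By \eqref{char} the left side gives $-\pi Y_x$.

By \eqref{oval}, the increment of $\frac1\pi\arg T_t$ along $\gamma$ differs from $t_x-\re A_x(y_x)$ by an integer. It is continuous on $\mathcal U$ and periodic in $t$, so by \eqref{tx} it equals $S_x+const$. Therefore
$$H_x=\frac1\pi\im\int_\gamma\sum_kc_k\omega_k+const .$$
For fixed $L$, the increment of $\arg T_t$ along any initial part of $\gamma$ is bounded uniformly in $t$. By bounded convergence we may take covariances under the integral sign.

By Cramer's rule, $c_k(y)$ times the density of $p$ is the determinant of $[\omega_l(p_j)]$ with $\omega_k$ replaced by $\xi_y$. Integrate it row by row, using $\oint_{C_j}\omega_l=\delta_{jl}$ and $\oint_{C_j}\xi_y=0$. This gives $\E c_k(y)=0$ and $\E\,c_k(y)f^x_j(p_j)=\pi\delta_{jk}\psi_j(y)$, which proves the first claim.

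On the circles, $2i\im\xi_y=\xi_y-\xi_{\bar y}$. Let $y\to y_0\in C_k$. The two poles merge and leave a point mass $-2\pi i$ at $y_0$. The rest converges to a holomorphic differential, which must be $2\pi i\omega_k$ because the periods vanish. So $\im\xi_y\to\pi(\omega_k-\delta_{y_0})$. In the same way $\im\xi_y\to0$ on the circles when $y\to C_\partial$, and $\xi_y\to0$ there when $y\to o$. These limits give the stated boundary values.
\end{proof}

\subsection{The ground state}\label{sec:ground}

For the ground state there is a discrete counterpart of Proposition \ref{zeros}. In this subsection $G=\Delta^{-1}$ and $G_x=G(x,\cdot)$.

Identify all lattice points of $\partial D$ to one vertex. The faces of the resulting planar graph are the lattice cells in $D$, which we label by their centers. Choose a root cell $o$ touching $\partial D$. Let $G^*$ be the Green function of the dual graph, with unit conductances and zero value at $o$. For cells $j,k\ne o$, let $C_j$ be the set of cells adjacent to $j$. Define a signed measure $\omega_k$ and a function $f_j^x$ on $C_j$ by
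$$\omega_k(j')=G^*(j,k)-G^*(j',k),\qquad f_j^x(j')=\tfrac12\,dG_x(jj').$$
Here $jj'$ denotes the primal edge separating $j$ from $j'$, directed as $i(j'-j)$.

Let $p_j\in C_j$ be the parent of $j$ in a uniform spanning tree of the dual graph rooted at $o$. The directed matrix-tree theorem states precisely that \eqref{det} holds. Define $S_x=\sum_jf_j^x(p_j)$, and define $M^x$ by \eqref{defM}.

\begin{proposition}\label{tree}
The ground state and the tree can be coupled so that, for every $x$, the difference $Y_x-S_x$ has mean zero and variance at most $G(x,x)/12$.
\end{proposition}

\begin{proof}
The vector $Y$ is uniformly distributed on the Voronoi cell of $\Z^V$ for the form $\cE_0$. This cell is
$$\{\phi:\ \Delta\phi=d^*u\text{ for an antisymmetric edge function }u\text{ with }|u|\le\tfrac12\}.$$
Indeed, for such $\phi$ and integer $N$ we have $\cE_0(\phi+N)-\cE_0(\phi)=2(u,dN)+\|dN\|_2^2\ge0$. Conversely, let $\phi$ lie in the Voronoi cell. Then $2(d\phi,d\chi)\le\|d\chi\|_1$ whenever $\pm\chi$ is the indicator of a subset of $V$. Decomposing into level sets extends this to all $\chi\in\R^V$, and duality produces $u$.

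For given $\phi$, the function $u$ is unique up to the change $u(jj')\mapsto u(jj')+w(j)-w(j')$ with $w(o)=0$. Among the $w$ that preserve $|u|\le\frac12$ there is a pointwise largest one. It is characterized by the existence, from every cell, of a dual path to $o$ along which $u=\frac12$. A dual cycle on which $|u|=\frac12$ forces a partial sum of the coordinates of $\Delta\phi$ to lie in $\frac12\Z$, and this has probability zero.

So almost every $\phi$ corresponds to a unique pair: a dual spanning tree, on which $u(jp_j)=\frac12$, and values $u_e\in(-\frac12,\frac12)$ on the complementary primal tree. For each tree the affine map $(u_e)\mapsto\Delta\phi$ has determinant $\pm1$. Hence the tree is uniform, and given the tree the $u_e$ are independent and uniform. Finally,
$$Y_x=(dG_x,u)=S_x+\sum_{e\in\text{primal tree}}dG_x(e)\,u_e,\qquad\|dG_x\|_2^2=G(x,x).\qedhere$$
\end{proof}

\section{Asymptotics of the kernel}

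\subsection{Potentials in the periodic array}

We return to the capacitance model. By a \emph{potential} in an open set we mean a continuous function that is harmonic off the discs, is constant on each disc, and has zero flux through each circle. Potentials obey the maximum principle. The function $u_p$ is a potential in the whole plane. Put $\varpi_p=2i\,\partial u_p$, a periodic differential, and for $Z\in\mathbb C$ write
$$Z^{[\kappa]}=\kappa\re Z+i\im Z .$$

\begin{lemma}\label{cell}
The integral of $\varpi_p$ along any path from $z$ to $z+v$, $v\in\LL$, equals $(i\bar pv)^{[\kappa]}$. If $f_p$ is a primitive of $\varpi_p$ on a circle $C_j$, then
$$\oint_{C_j}f_p\,\varpi_q=\rho(\kappa^2-1)\,p\times q .$$
\end{lemma}

\begin{proof}
The imaginary part of the period is $p\cdot v$. The real part is additive in $v$, so it equals $-J\times v$ for some vector $J$. By Green's formula, $\rho\,J\cdot q$ is the integral of $\nabla u_p\cdot\nabla u_q$ over a period cell, which is $\rho\kappa\,p\cdot q$. So $J=\kappa p$.

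Since $\varpi_p\wedge\varpi_q=0$, we can move the second integral to the boundary of a period cell. There it equals the $2\times2$ determinant of the periods of $\varpi_p$ and $\varpi_q$. This is bilinear and antisymmetric in $p,q$. For $p=1$, $q=i$ it equals $\rho\,(i\cdot i+\kappa\cdot\kappa)$.
\end{proof}

\begin{lemma}\label{reg}
Let $U$ be a potential in the ball $B(k,d)$, where $k\in\LL$ and $d\ge10$, and let $|U|\le1$. Then the lattice differences of $U|_\LL$ of order $m\le2$ are $O(d^{-m})$ in $B(k,d/2)$. Within distance $3$ of $k$ we have $2i\,\partial U=\varpi_p+O(d^{-2})$, where $p$ is the lattice gradient of $U$ at $k$. The same holds for a potential in $B(k,d)\cap D$ that vanishes on $C_\partial$, if the ball meets only one side of $D$.
\end{lemma}

\begin{proof}
Lattice differences of potentials are potentials. Caccioppoli's inequality holds for them, with cutoff functions that are constant on the discs. Iterating it bounds the $\ell^2$ norm of the differences of order $m$ by $C_md^{1-m}$ on a slightly smaller ball. The discrete Sobolev inequality then gives the pointwise bounds.

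The function $U-U(k)-u_p(\cdot-k)$ is $O(d^{-2}|j-k|^2)$ on $K_j$, and the harmonic measure of distant discs is exponentially small. This gives the second claim. For the last claim, reflect $U$ oddly across the side, which is an axis of symmetry of $\LL$.
\end{proof}

\begin{lemma}\label{green}
For $|j|\le L/2$ and $z\in\Omega$,
\begin{equation}\label{Glog}
 G_j(z)=\frac1{2\pi\kappa}\log\frac L{|z-j|_+}+O(1).
\end{equation}
Let $j\ne k$ be points of $V$, at least one of them in $W$, and let $k$ be at distance at least $L/4$ from the corners of $D$. Then within distance $3$ of $k$,
\begin{equation}\label{omega}
 \omega_j=\varpi_{\g(k-j)/\kappa}+O(\eta(d)/d),\qquad d=|j-k| .
\end{equation}
\end{lemma}

\begin{proof}
The capacitance matrix of the infinite array generates a symmetric random walk on $\LL$ with exponential tails. Its symbol is $\rho\kappa|\zeta|^2+O(|\zeta|^4)$. By \cite{FU} its potential kernel is $\frac1{2\pi\kappa}\log|k|+const+O(|k|^{-2})$.

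Add to $G_j$ the harmonic extension of this kernel, centered at $j$. The result is a potential in $D$. It has oscillation $O(1)$ on $C_\partial$, hence everywhere, and this is \eqref{Glog}. For $d\le L/10$, \eqref{omega} now follows from Lemma \ref{reg}. For $d>L/10$ we have $\eta(d)=1$. In this case $G_j$ is bounded on $B(k,L/20)$, by \eqref{Glog} and the symmetry of $G$, and Lemma \ref{reg} applies again.
\end{proof}

\subsection{Estimates common to both models}

Let $|\omega_k|(C_j)$ be the total variation of $\omega_k$ on $C_j$. Let $\rho'$ be the area per index $j$. Thus $\rho'=\rho$ in the capacitance model, and $\rho'$ is the area of a lattice cell for the ground state.

\begin{proposition}\label{four}
In both models the following hold for $|x|\le\ell$.
\begin{enumerate}
\item[(a)] $\sum_k|\omega_j|(C_k)^2\le C\log L$ for every $j$.
\item[(b)] $|\omega_k|(C_j)\le C/|j-k|_+$ for $j,k\in W$.
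\item[(c)] $\osc f_j^x\le C/|j-x|_+$ for $j\in W$, and $\sum_{j\notin W}(\osc f_j^x)^2\le C\log\log L$.
\item[(d)] For $j,k\in W$ with $j\ne x,k$, and with $R=|j-x|$, $d=|j-k|$,
$$M^x_{jk}=\pm\alpha\rho'\,\g(j-x)\times\g(j-k)+O\Bigl(\frac{\eta(R)+\eta(d)}{Rd}\Bigr).$$
\end{enumerate}
The sign depends only on the model. In the capacitance model it is $+$, and (d) holds for all $k\in V\setminus\{j\}$.
\end{proposition}

\begin{proof}
Consider the capacitance model. By Schwarz reflection, $|\omega_j|(C_k)^2$ is at most a constant times the Dirichlet integral of $G_j$ over a fixed collar around $C_k$. The full Dirichlet integral is $G(j,j)$. This is $O(\log L)$ because $\cE\ge c\,\cE_0$, which proves (a).

Next, $\osc f^x_j\le|\omega_x|(C_j)$, so Lemma \ref{green} gives (b) and the first part of (c). The flux of $G_x$ through almost every level line is $1$. Hence its Dirichlet integral over $\{G_x\le s\}$ is at most $s$. By \eqref{Glog}, $G_x\le C\log\log L$ outside $B(x,\ell/2)$, and the second part of (c) follows.

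For (d), insert \eqref{omega} for $\omega_x$ and $\omega_k$ into \eqref{defM} and use Lemma \ref{cell}. The coefficient is $\rho(\kappa^2-1)/\kappa^2=\alpha\rho$.

For the ground state, (a) follows from $G^*(j,j)\le C\log L$, the usual bound on effective resistance. The primal lattice has conductivity $\kappa_0=1$ (square) or $\kappa_0=\sqrt3$ (triangular), and the dual lattice has conductivity $1/\kappa_0$. Their whole-plane Green functions are logarithms up to a constant and an error $O(|z|^{-2})$ \cite{CS}. In $B(0,L/2)$, the functions $G_x$ and $G^*(\cdot,k)$ differ from these by discrete harmonic functions of size $O(\log L)$. The gradients of those differences in $W$ are therefore $O(1/\ell)$.

This gives (b), and (c) follows as before. A primal edge is $\kappa_0$ times as long as a dual edge, so
\begin{align*}
 f_j^x(j')&=-\tfrac12\,\g(j-x)\times(j'-j)+O(\eta(R)/R),\\
 \omega_k(j')&=-\kappa_0\,\g(j-k)\cdot(j'-j)+O(\eta(d)/d).
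\end{align*}
On both lattices $\kappa_0\sum_{j'}(j'-j)\otimes(j'-j)=2\rho'\cdot{\rm Id}$. This proves (d) with $\alpha=1$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Linear statistics}

This subsection applies to both models. Define the truncated statistic
$$\hat S_x=\sum_{j\in W,\ j\ne x}f_j^x(p_j).$$
By \eqref{det}, for $j\ne k$ and any functions $f_j,h_k$,
\begin{equation}\label{cov}
 \Cov\bigl(f_j(p_j),h_k(p_k)\bigr)=-\int_{C_j}f_j\,\omega_k\int_{C_k}h_k\,\omega_j .
\end{equation}

\begin{lemma}\label{trunc}
$\Var(S_x-\hat S_x)=O(\log L\,\log\log L)$.
\end{lemma}

\begin{proof}
For $j\ne k$ the measure $\omega_k$ has total mass zero on $C_j$. So \eqref{cov} is bounded by
$$\osc f_j\,|\omega_k|(C_j)\cdot\osc h_k\,|\omega_j|(C_k)\le\tfrac12(\osc f_j)^2|\omega_j|(C_k)^2+\tfrac12(\osc h_k)^2|\omega_k|(C_j)^2 .$$
By (a), $\Var\sum f_j(p_j)\le C\log L\sum(\osc f_j)^2$. Now use (c).
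\end{proof}

\begin{lemma}\label{loglog}
For $|x|,|y|\le\ell$,
$$\Cov(\hat S_x,\hat S_y)=\frac{\alpha^2}{16\pi^2}\bigl(\log^2L-\log^2|x-y|_+\bigr)+O(\log L\,\log\log L).$$
\end{lemma}

\begin{proof}
Put $R_j=\min(|j-x|_+,|j-y|_+)$, so that $\sum_{j\in W}R_j^{-2}=O(\log L)$. By (c) the diagonal terms contribute $O(\log L)$. What remains is $-\sum_{j\ne k}M^x_{jk}M^y_{kj}$.

The terms with $|j-k|>R_j/2$ also contribute $O(\log L)$, because
$$\sum_{k:\,|j-k|>R_j/2}\frac1{|k-y|_+\,|j-k|^2}=O(1/R_j).$$
So do the indices $j$ with $R_j>\ell/2$. For the other terms all $k$ in the ball $B(j,R_j/2)$ lie in $W$, and we insert (d). Since $\sum_j\eta(|j-x|_+)/(|j-x|_+|j-y|_+)=O(\log\log L)$, the errors in (d) contribute $O(\log L\log\log L)$. Replacing $\g(k-y)$ by $\g(j-y)$ costs $O(\log L)$.

Next, for $p,q\in\mathbb C$,
$$\rho'\sum_{0<|j-k|\le R/2}[p\times\g(j-k)]\,[q\times\g(j-k)]=\frac{p\cdot q}{4\pi}\log R+O(|p||q|).$$
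As $\g$ is odd, we are left with
$$\frac{\alpha^2}{4\pi}\,\rho'\sum_{R_j\le\ell/2}\g(j-x)\cdot\g(j-y)\,\log R_j .$$
The region $|j-x|\le2|x-y|_+$ contributes $O(\log L)$. Outside it we may replace $y$ by $x$, again at a cost $O(\log L)$. The result is
$$\frac{\alpha^2}{8\pi^2}\int_{|x-y|_+}^{\ell}\log s\,\frac{ds}s+O(\log L),$$
and $\log^2\ell=\log^2L+O(\log L\log\log L)$.
\end{proof}

\begin{lemma}\label{clt}
Let $S$ be a fixed real linear combination of $\hat S_{x_1},\dots,\hat S_{x_m}$, where $|x_a|\le\ell$. Every cumulant of $S$ of order at least $2$ is $O(\log^2L)$.
\end{lemma}

\begin{proof}
Put $R_j=\min_a|j-x_a|_+$. Write $S-\E S=\sum_{j\in W}f_j(p_j)$ with $\E f_j(p_j)=0$ and $|f_j|\le C/R_j$. For complex $s$ with $|s|\le1$, \eqref{det} gives $\E e^{s(S-\E S)}=\det(1+Q)$, where
$$Q_{jk}=\Bigl(\frac{R_j}{R_k}\Bigr)^{1/2}\int_{C_j}(e^{sf_j}-1)\,\omega_k,\qquad|Q_{jk}|\le\frac{C|s|}{(R_jR_k)^{1/2}\,|j-k|_+},\qquad j,k\in W .$$
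We have $\sum_kR_k^{-3/2}/|j-k|_+\le CR_j^{-1/2}$. So the Schur test with weight $1/R_j$ gives $\|Q\|\le C|s|$. Also $\|Q\|_{HS}^2=O(\log^2L)$, and $\operatorname{tr}Q=O(\log L)$ because the $f_j$ are centered. Thus $\log\det(1+Q)$ is analytic and $O(\log^2L)$ on a fixed disc around $s=0$. Apply Cauchy's estimates.
\end{proof}

\subsection{The remainder in the capacitance model}

\begin{lemma}\label{rem}
For $|x|\le\ell$ we have $\Cov(H_x,\hat S_x)=O(\log L\,\log\log L)$.
\end{lemma}

\begin{proof}
Fix a point $y_*$ off the discs. For each unit lattice vector $v$, fix an arc from $y_*$ to $y_*+v$ that avoids the discs. Take a shortest lattice path within bounded distance of the segment $[o,x]$. Let $\gamma$ consist of a translate of one of these arcs for each step $k\to k+v$ of the path, together with pieces of bounded length at the two ends. By Proposition \ref{klein} we must estimate
$$\sum_{j\in W\setminus\{x\}}\im\int_\gamma\psi_j\,\omega_j .$$

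\emph{Step 1: the far field of $\psi_j$.} Fix $j$ and write
$$R=|j-x|,\qquad d=|k-j|_+,\qquad\epsilon=\eta(R)+\eta(d),\qquad\beta_j=-\frac{\alpha\rho}{2\pi}\,\g(j-x).$$
The function $\im\psi_j$ has a single-valued conjugate, so it is a potential away from $K_j$. By Proposition \ref{klein} it vanishes on $C_\partial$ and is $O(1/R)$ on $C_j$. By (d), its value on $C_k$ for $k\ne j$ is
$$\im\frac{\beta_j}{k-j}+O\Bigl(\frac\epsilon{Rd}\Bigr).$$
By Lemma \ref{reg}, its second differences are $O(1/(Rd^3))$ away from the corners of $D$. Interpolating between the last two estimates, we may differentiate the first of them, at the price of halving the exponent $c$ in $\eta$. Since $d\psi_j=2i\,\partial\im\psi_j$, Lemmas \ref{cell} and \ref{reg} show that the increment of $\psi_j$ over a step $k\to k+v$ is
$$\Bigl(-\frac{\beta_jv}{(k-j)^2}\Bigr)^{[\kappa]}+O\Bigl(\frac\epsilon{Rd^2}\Bigr).$$
Sum these increments from $o$, where $\psi_j=0$, along a lattice path that avoids the corners and approaches $k$ from the side opposite to $j$. On the arc attached to $k\ne j$ we obtain
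\begin{equation}\label{psi}
 \psi_j=\Bigl(\frac{\beta_j}{k-j}\Bigr)^{[\kappa]}+O\Bigl(\frac\epsilon{Rd}\Bigr).
\end{equation}
The same argument gives $|\psi_j|\le C/(Rd)$ and $|d\psi_j|\le C/(Rd^2)$ on all of $\gamma$, with $d$ the distance to $j$ plus $1$.

\emph{Step 2: one step of $\gamma$.} By \eqref{omega} and Lemma \ref{cell}, the integral of $\omega_j$ over the step $k\to k+v$ is
$$\Bigl(\frac{v}{2\pi i\kappa\,(k-j)}\Bigr)^{[\kappa]}+O(\eta(d)/d).$$
We now use the identity $\im(Z_1^{[\kappa]}Z_2^{[\kappa]})=\kappa\im(Z_1Z_2)$. Together with \eqref{psi} it shows that, for $j\neq k$, this step contributes
\begin{equation}\label{step}
 \im\frac{\beta_j\,v}{2\pi i\,(k-j)^2}+O\Bigl(\frac\epsilon{Rd^2}\Bigr).
\end{equation}

\emph{Step 3: summation.} Fix the step and put $R_k=|k-x|_+$. The term $j=k$ and the terms with $|j-k|>R_k/2$ add up to $O(1/R_k)$. For the remaining $j$, the errors in \eqref{step} add up to
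\begin{equation}\label{err}
 O\bigl((\eta(R_k)\log L+\log\log L)/R_k\bigr).
\end{equation}
If $R_k>\ell/2$, the main terms obey the same bound, since then $\eta(R_k)$ is bounded below.

Otherwise the ball $B(k,R_k/2)$ lies in $W$. Replacing $\beta_j$ by $\beta_k$ costs $O(1/R_k)$. The sum of $(k-j)^{-2}$ over the punctured ball is zero, because $\LL$ has a rotational symmetry of order $4$ or $6$. So every step contributes at most \eqref{err}.

The path has $O(1)$ steps at each distance from $x$, and the two end pieces contribute $O(1)$. Summing \eqref{err} proves the lemma.
\end{proof}

\subsection{End of the proof}

We claim that in both models
\begin{equation}\label{close}
 \Var(Y_x-\hat S_x)=O(\log L\,\log\log L).
\end{equation}
For the ground state this follows from Proposition \ref{tree} and Lemma \ref{trunc}. For the capacitance model, Proposition \ref{upper} and $Y_x=S_x+H_x$ give
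\begin{align*}
 \Var(Y_x-\hat S_x)&\le\Var S_x-2\Cov(Y_x,\hat S_x)+\Var\hat S_x\\
 &=\Var(S_x-\hat S_x)-2\Cov(H_x,\hat S_x),
\end{align*}
and Lemmas \ref{trunc} and \ref{rem} apply.

We have $\E Y_x=0$, by Lemma \ref{poisson} in the capacitance model and by the symmetry $t\mapsto-t$ for the ground state. Formula \eqref{maineq} follows from \eqref{close}, Lemma \ref{loglog} and the Cauchy--Schwarz inequality.

By Lemma \ref{clt}, the cumulants of order at least $3$ of any linear combination of the $\hat S_{x_a}/\log L$ tend to zero. With \eqref{close} this gives the Gaussian limit. The thermal variance is given by Lemma \ref{poisson} and \eqref{Glog}. This completes the proof of Theorem \ref{main}.\qed

\end{document}
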